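\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}

\title{Accelerating Planar Diameter Computation\\ via Compression of the Distance Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Breadth-first search from every vertex finds the diameter of an $n$-vertex
planar graph in $O(n^2)$ time. Voronoi diagrams reduce this to
$\tilde O(n^{5/3})$, and the best bound known to us for unweighted undirected
graphs is $\tilde O(n^{8/5})$. Near-linear time has been out of reach even for
triangulations.

Hermelin, Landau, Landau and Weimann accelerated edit-distance computation by
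using a straight-line program to name the repeated blocks of a large table, and
processing each distinct block once. We apply this idea to the distance matrix
of a planar graph. Planarity forces the matrix to have a small straight-line
program, and we show how to build this program at a logarithmic cost per rule,
without ever writing down the matrix.

For every unweighted undirected planar graph we compute the diameter, all
eccentricities and the Wiener index deterministically in $O(n^{3/2}\log n)$
time. If the faces have bounded size, as in a triangulation, the time drops to
$O(n\log^2 n)$, and we also obtain an exact distance oracle with $O(n\log n)$
space and $O(\log n)$ query time. Finally, two strings of length $n$ can be
preprocessed in $O(n^2\log^2 n)$ time so that the edit distance between any two
of their substrings is returned in $O(\log n)$ time.
\end{abstract}

\section{Introduction}

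The \emph{eccentricity} of a vertex is its largest distance to another vertex.
The largest eccentricity in a graph is its \emph{diameter}, the smallest is its
\emph{radius}, and the sum of all pairwise distances is its \emph{Wiener index}.
Unless stated otherwise, graphs in this paper are connected, undirected and
unweighted. We work on a RAM with $O(\log n)$-bit words, and $\tilde O$ hides
polylogarithmic factors.

All of these quantities can be read off the $n\times n$ distance matrix. In a
planar graph a row of the matrix costs $O(n)$ time, so the whole matrix costs
$O(n^2)$. Wulff-Nilsen~\cite{WN} saved almost a logarithmic factor.
Cabello~\cite{Cab} gave the first truly subquadratic algorithm, with running
time $\tilde O(n^{11/6})$, and Gawrychowski, Kaplan, Mozes, Sharir and
Weimann~\cite{GKMSW} improved it to $\tilde O(n^{5/3})$. Both algorithms use
Voronoi diagrams and allow weights and directions. For unweighted undirected
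graphs, Fredslund-Hansen, Mozes and Weimann~\cite{FMW} recently obtained
$\tilde O(n^{8/5})$.\footnote{This preprint is quoted from memory. No proof
below depends on it.} Whether near-linear time suffices is a long-standing open
problem. Linear time is known for special classes, such as plane triangulations
whose inner vertices have degree at least six~\cite{CDV}.

A companion problem is to store the matrix. The best exact \emph{distance
oracles} for planar graphs have either $n^{1+o(1)}$ space and $O(\log^2 n)$
query time, or $\tilde O(n)$ space and $n^{o(1)}$ query time~\cite{CGLMPWW}. It
is open whether both overheads can be polylogarithmic. To our knowledge this has
been open even for the grid that encodes the edit distances between the
substrings of two strings~\cite{CGMW}.

One problem asks for a summary of the matrix, and the other for random access to
it. For a string that is given by a small grammar, both tasks are easy. This
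suggests the following question:
\begin{quote}
``Does the distance matrix of a planar graph have a small grammar, and can that
grammar be found in time close to its size?''
\end{quote}

\subsection{Straight-line programs}

A \emph{straight-line program} (SLP) is an acyclic grammar with one rule per
variable, so that every variable generates a single string. Our strings consist
of integers, and we write $X+c$ for the string $X$ with $c$ added to each entry.
A rule either lists $O(1)$ integers explicitly, or has one of the forms
\[
X\to (Y+c) \qquad\text{and}\qquad X\to (Y+c)\,(Z+c').
\]
The \emph{size} of the program is its number of rules. One bottom-up pass gives
the length, the maximum and the sum of every generated string.

\begin{example}
The rules $Y_0\to 0$ and $Y_{t+1}\to (Y_t+0)\,(Y_t+2^t)$ make $Y_t$ generate
$0,1,\ldots,2^t-1$. These are the distances from an endpoint of a path on $2^t$
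vertices, described by $t+1$ rules.
\end{example}

Hermelin, Landau, Landau and Weimann~\cite{HLLW} use the SLPs of two strings to
cut the edit-distance table into blocks, many of which coincide. They keep a
repository with one boundary-distance table for each distinct block. For
rational scores the tables are stored succinctly, and each is derived from
tables one level away in the grammar rather than from the block itself. We
follow the same plan. Our blocks are the restrictions of the rows of the
distance matrix to connected subgraphs, and our succinct tables are small planar
graphs. The difference is that no grammar comes with the input. The repetitions
are supplied by planarity, and the algorithm has to discover them.

\subsection{Our results}

Our main result applies to all planar graphs.

\begin{theorem}\label{thm:main}
Given an unweighted undirected planar graph on $n$ vertices, one can compute the
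eccentricity and the distance sum of every vertex, and hence the diameter, the
radius and the Wiener index, deterministically in $O(n^{3/2}\log n)$ time.
\end{theorem}

Only large faces keep the method from running in near-linear time. For graphs
with small faces, including all triangulations and quadrangulations, it settles
both open problems above.

\begin{theorem}\label{thm:faces}
Let $G$ be an unweighted undirected plane graph on $n$ vertices in which every
face has length at most $\Delta$. In $O(\Delta^2 n\log^2 n)$ time one can
compute all the quantities of Theorem~\ref{thm:main}, and also a data structure
of size $O(\Delta^2 n\log n)$ that returns the exact distance between any two
vertices in $O(\log n)$ time.
\end{theorem}

In the last section we return to strings, and settle the oracle problem for edit
distance with small integer costs. This covers the Levenshtein distance and the
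longest common subsequence.

\begin{theorem}\label{thm:edit}
Suppose that all editing costs are integers between $0$ and a constant $W$. Two
strings of length at most $n$ can be preprocessed in $O(n^2\log^2 n)$ time into
a data structure of size $O(n^2\log n)$ that returns the edit distance between
any substring of the first and any substring of the second in $O(\log n)$ time.
\end{theorem}

We do not obtain near-linear time for planar graphs with arbitrary faces, and we
do not improve the bounds for arbitrary edge weights. Those problems remain
open.

\subsection{Related Work}

Li and Parter~\cite{LP} proved that the vertices of a planar graph have only
$O(k^3)$ distinct distance vectors to a face of length $k$, up to additive
constants. These vectors are called \emph{patterns}. Fredslund-Hansen, Mozes and
Wulff-Nilsen~\cite{FMWN} passed patterns from a region to its subregions, and
obtained a constant-time oracle of size $O(n^{5/3+\varepsilon})$. Our grammar is
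a chain of this kind. Mozes, Wallheimer and Weimann~\cite{MWW} observed that the
patterns of adjacent vertices differ in at most two slopes, and conjectured that
there are only $O(k^2)$ patterns. The conjecture is proved in~\cite{FMW}, and is
the source of the $\tilde O(n^{8/5})$ bound. We include a proof
(Lemma~\ref{lem:count}), but the result is not ours.

In combinatorial terms, the patterns form a \emph{weakly separated} family. Such
families were introduced and counted by Leclerc and Zelevinsky~\cite{LZ}. The
drawing in Lemma~\ref{lem:planar} is the one used for them by Oh, Postnikov and
Speyer~\cite{OPS}; see also~\cite{DKK}. We give a direct metric proof that it
has no crossings. Planar graphs of size $O(k^2)$ that preserve only the
distances \emph{among} $k$ vertices of a face are also known~\cite{CO}.

The new step is to use the quotient of a graph by its patterns as a planar
substitute for the graph. The substitute preserves the distances from
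\emph{every} vertex to the face. It can be glued to other planar graphs and then
compressed again, and this is what makes the grammar cheap to construct.

For substring queries, Sakai~\cite{Sak} gave a quadratic-size structure for the
longest common subsequence with polynomial query time. Charalampopoulos,
Gawrychowski, Mozes and Weimann~\cite{CGMW} achieved $n^{2+o(1)}$ preprocessing
time and space with $\log^{2+o(1)}n$ query time. Theorem~\ref{thm:edit} improves
all three bounds for small integer costs.

\section{The Pattern Graph}\label{sec:pattern}

This section describes the succinct table that our algorithm stores in its
repository. A \emph{disc} is a connected simple bipartite plane graph $H$ whose
outer face is bounded by a simple cycle $s_0,\ldots,s_{k-1}$. The $s_i$ are its
\emph{terminals}, and their indices are taken modulo $k$.

We regard each edge as a segment of length one. A \emph{point} of $H$ is a
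vertex or a point on an edge. For a point $x$, let $d_x$ be the function that
maps each terminal to its distance from $x$ in $H$. If $uu'$ is an edge, then
$d_u-d_{u'}$ takes only the values $\pm1$, because $H$ is bipartite. Hence the
point $x$ at distance $\lambda$ from $u$ on this edge satisfies
\begin{equation}\label{eq:affine}
d_x=(1-\lambda)\,d_u+\lambda\, d_{u'}.
\end{equation}

The \emph{depth} of a vertex $u$ is $c(u)=\min_i d_u(s_i)$, and its
\emph{pattern} is $p_u=d_u-c(u)$. For a function $F$ on the terminals, its
\emph{slopes} are $\nabla F(i)=F(s_{i+1})-F(s_i)$. The slopes of any function
sum to zero. The slopes of a pattern are $\pm1$, and they determine the pattern.
Everything below follows from one standard consequence of planarity.

\begin{lemma}\label{lem:unimodal}
Let $F=d_x-d_y$ for two points $x,y$ of a disc. There are no four terminals
$a,b,a',b'$, in this cyclic order, with
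$\min\{F(a),F(a')\}>\max\{F(b),F(b')\}$. Consequently, going around the cycle,
$F$ is nondecreasing from any minimum to any maximum, and nonincreasing from
there back to the minimum.
\end{lemma}

\begin{proof}
Extend $F$ to all points $z$ by $F(z)=d(x,z)-d(y,z)$. If $w$ lies on a shortest
path from $x$ to $z$, then $F(w)=d(x,z)-d(w,z)-d(y,w)\le F(z)$. Symmetrically,
$F(w)\ge F(z)$ if $w$ lies on a shortest path from $y$ to $z$.

Suppose the four terminals exist. The shortest paths from $x$ to $b$ and $b'$
contain a curve joining $b$ to $b'$ on which $F\le\max\{F(b),F(b')\}$. The
shortest paths from $y$ to $a$ and $a'$ contain a curve joining $a$ to $a'$ on
which $F\ge\min\{F(a),F(a')\}$. The two curves are disjoint. But they join
alternating points on the boundary of a disc, so they must meet.

For the consequence, a strict decrease on the way from the minimum to the
maximum would, together with these two extremes, give four such terminals. The
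same holds for a strict increase on the way back.
\end{proof}

\begin{lemma}[\cite{FMW}, see also \cite{LZ}]\label{lem:count}
A disc with $k$ terminals has at most $k^2$ distinct patterns.
\end{lemma}

\begin{proof}
Shift every pattern so that it is zero at $s_0$, and store the sequences of
values at $s_0,\ldots,s_{k-1}$ in a trie. A prefix ending at $s_t$ is
\emph{branching} if it continues both with slope $+1$ and with slope $-1$. The
number of patterns is one more than the number of branching prefixes.

We claim that two different branching prefixes $\alpha,\beta$ ending at $s_t$
have different last values. Otherwise they differ at some $s_i$ with $0<i<t$,
say $\alpha(s_i)>\beta(s_i)$. Continue $\alpha$ with slope $+1$ and $\beta$ with
slope $-1$, and complete both to shifted patterns. Their difference is zero at
$s_0$, positive at $s_i$, zero at $s_t$ and positive at $s_{t+1}$. This
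contradicts Lemma~\ref{lem:unimodal}. The last value has $t+1$ possibilities, so
there are at most $\sum_{t=0}^{k-2}(t+1)<k^2$ branching prefixes.
\end{proof}

\begin{definition}[pattern graph]
The \emph{pattern graph} $\widehat H$ of a disc $H$ is the simple graph whose
vertices are the patterns of $H$, with an edge $pq$ whenever $p\ne q$ and some
edge $uu'$ of $H$ has $p_u=p$ and $p_{u'}=q$. Traversing this edge from $p$ to
$q$ has length $\max_i\,(p(s_i)-q(s_i))$.
\end{definition}

If $uu'$ is an edge with $p_u\ne p_{u'}$, then $d_u-d_{u'}$ takes both of the
values $\pm1$. The length from $p_u$ to $p_{u'}$ is therefore
\begin{equation}\label{eq:length}
1-c(u)+c(u')\in\{0,1,2\}.
\end{equation}
Lengths in $\widehat H$ thus depend on the direction, but they are nonnegative.
The pattern of a terminal vanishes only at that terminal, so distinct terminals
have distinct patterns. We identify each terminal with its pattern. The outer
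cycle of $H$ is then a simple cycle of $\widehat H$, with length one on every
edge in both directions.

\begin{lemma}\label{lem:dist}
For every vertex $u$ and terminal $s$ of $H$, the distance from $p_u$ to $s$ in
$\widehat H$ is $p_u(s)=d_u(s)-c(u)$.
\end{lemma}

\begin{proof}
A step from $p$ to $q$ has length at least $p(s)-q(s)$. Hence every walk from
$p_u$ to $s$ has length at least $p_u(s)-p_s(s)=p_u(s)$. Conversely, sum the
nonnegative quantities~\eqref{eq:length} along a shortest path from $u$ to $s$
in $H$. The sum telescopes to $d_u(s)-c(u)$. Omitting the steps that do not
change the pattern leaves a walk in $\widehat H$ of at most this length.
\end{proof}

Identifying vertices that are far apart usually destroys planarity. We now show
that here it does not. Let $v_i=(i,i^2)$ for $0\le i<k$. These are the vertices
of a strictly convex polygon, in cyclic order. Map each point $x$ of $H$ to
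\begin{equation}\label{eq:phi}
\Phi(x)=\sum_{i=0}^{k-1}\nabla d_x(i)\,v_i\ \in\mathbb R^2 .
\end{equation}

\begin{lemma}\label{lem:planar}
Two vertices of $H$ have the same pattern if and only if they have the same
value of $\Phi$. Placing each pattern $p_u$ at $\Phi(u)$ gives a crossing-free
straight-line drawing of $\widehat H$ whose outer face is bounded by the cycle
$s_0,\ldots,s_{k-1}$. In particular, $\widehat H$ has $O(k^2)$ edges.
\end{lemma}

\begin{proof}
Let $x,y$ be points and let $F=d_x-d_y$. If $L$ is an affine function on the
plane with linear part $L_0$, then, because the slopes of $F$ sum to zero,
\begin{equation}\label{eq:L}
L_0\big(\Phi(x)-\Phi(y)\big)=\sum_i \nabla F(i)\,L(v_i).
\end{equation}

\emph{Injectivity.} Suppose that $F$ is not constant. By
Lemma~\ref{lem:unimodal}, the indices split into two nonempty cyclic intervals,
with $\nabla F\ge0$ on the first and $\nabla F\le0$ on the second. By convexity,
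some $L$ is positive on the points $v_i$ of the first interval and negative on
those of the second. Then~\eqref{eq:L} is positive. Hence $\Phi(x)=\Phi(y)$
holds exactly when $\nabla d_x=\nabla d_y$. This proves the first claim.

\emph{No crossings.} Let $uu'$ be an edge with $p_u\ne p_{u'}$.
By~\eqref{eq:affine}, $\Phi$ maps it affinely onto the segment from $\Phi(u)$ to
$\Phi(u')$. The function $d_u-d_{u'}$ takes two values and obeys
Lemma~\ref{lem:unimodal}. So $p_u$ and $p_{u'}$ differ in exactly two slopes,
which are $(+1,-1)$ in one pattern and $(-1,+1)$ in the other.

For an interior point $x$ of the edge, exactly these two slopes of $d_x$ lie
strictly between $-1$ and $1$. Thus $\nabla d_x$ is not the slope vector of a
vertex, and it determines the pair $\{p_u,p_{u'}\}$. By injectivity, the
interior of the segment contains no vertex of the drawing and meets no other
edge of it.

\emph{The outer face.} Let $y$ be the midpoint of the edge $s_js_{j+1}$. We show
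that the open ray from $\Phi(y)$ in direction $v_{j+1}-v_{j-1}$ avoids the
drawing. Let $x$ be any point of $H$, and let $F=d_x-d_y$. A shortest path from
$y$ to a terminal $s$ passes through some $s'\in\{s_j,s_{j+1}\}$, and then
$F(s)\le F(s')$. So $F$ has a maximum at $s_j$ or at $s_{j+1}$.

By Lemma~\ref{lem:unimodal}, there is an index $m\ne j$ such that $\nabla F\le0$
strictly between $j$ and $m$, and $\nabla F\ge0$ strictly between $m$ and $j$,
in the cyclic order. Choose a nonzero $L$ that vanishes at $v_j$ and $v_m$, is
negative at the points of the first range, and is positive at those of the
second. Then~\eqref{eq:L} is nonnegative. On the other hand,
$L(v_{j+1})\le0\le L(v_{j-1})$, and at most one of these two values is zero. So
$L_0(v_{j+1}-v_{j-1})<0$, and $\Phi(x)$ is not on the ray.

It follows that every edge of the terminal cycle touches the unbounded face. No
path outside the cycle can join two different terminals, since it would cut some
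edge of the cycle off from that face. If anything lay outside the cycle, there
would therefore be a nonterminal vertex $p$ all of whose paths to the cycle
first meet it at the same terminal $s$. By Lemma~\ref{lem:dist}, $p$ and $p_s$
would differ by a constant. They would then be equal, a contradiction.

The bound on the number of edges follows from Lemma~\ref{lem:count} and Euler's
formula.
\end{proof}

\section{Acceleration via Straight-Line Programs}\label{sec:framework}

We now give the procedure that underlies all three theorems. Its input is a
connected simple bipartite plane graph $G$, some of whose vertices are
\emph{marked}. Only distances between marked vertices are of interest. We write
$|R|$ for the number of edges of a graph $R$.

A \emph{piece} is a connected subgraph $R$ of $G$ with at least two edges. Each
face $h$ of $R$ is bounded by one closed walk, whose length we denote by $|h|$.
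A face of $R$ that is not a face of $G$ is a \emph{hole}.

\begin{definition}[hierarchy]
A \emph{hierarchy} is a rooted tree of pieces with root $G$. Each internal piece
has one or two children. They are subgraphs of it, and together they contain all
its marked vertices. Each leaf has $O(1)$ marked vertices. The \emph{cost} of a
piece $R$ is
\[
\min\Big\{\,|G|,\ \ |R|+\sum_{h\text{ a hole of }R}|h|^2\Big\},
\]
and the cost of the hierarchy is the sum of the costs of its pieces.
\end{definition}

Cutting $G$ along the boundary walk of a face $h$ of $R$ produces a disc $H_h$.
It consists of everything that $G$ has inside $h$, together with a simple cycle
that has one terminal for each corner of $h$. We recover $G$ by gluing each
$H_h$ back into its face.

Let $\Gamma_R$ be the graph obtained by gluing in $\widehat H_h$ instead, for
every face $h$ of $R$. By Lemma~\ref{lem:planar}, $\Gamma_R$ is a plane graph,
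possibly with parallel edges, that contains $R$ with its original embedding. If
$h$ is not a hole, then $\widehat H_h$ is just the boundary cycle. In
particular, $\Gamma_G=G$. Every edge of $\Gamma_R$ comes from a different edge
of $G$, so Lemma~\ref{lem:planar} gives the following.

\begin{observation}\label{obs:size}
The size of $\Gamma_R$ is at most a constant times the cost of $R$.
\end{observation}

Assign each marked vertex to one leaf that contains it, and order the marked
vertices by a left-to-right traversal of the leaves. For a piece $R$ and a
vertex $x$ of $\Gamma_R$, the variable $X(R,x)$ will generate the distances in
$\Gamma_R$ from $x$ to the marked vertices assigned to the leaves below $R$, in
this order. Thus $X(G,u)$ generates the row of $u$ in the distance matrix.

\medskip
\noindent\textbf{Block Distance Matrix}
\begin{enumerate}
\item Construct a repository of the graphs $\Gamma_R$ from the top down,
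deriving the graph of each piece from the graph of its parent.
\item For each child $R_i$ of $R$ and each vertex $x$ of $\Gamma_R$, record a
vertex $x_i$ of $\Gamma_{R_i}$ and an integer $c_i$ such that
\begin{equation}\label{eq:rule}
d_{\Gamma_R}(x,v)=c_i+d_{\Gamma_{R_i}}(x_i,v)
\quad\text{for every vertex $v$ of $R_i$.}
\end{equation}
\item Output the rule $X(R,x)\to (X(R_1,x_1)+c_1)\,(X(R_2,x_2)+c_2)$, omitting
the second factor if $R$ has one child.
\item For each leaf $R$, list the strings $X(R,x)$ explicitly.
\end{enumerate}

Only steps 1 and 2 need work. We first record what happens when discs are
replaced by their pattern graphs. Let $K$ be formed from a graph $K_0$ by gluing
discs onto closed walks of $K_0$, and let $\widehat K$ be formed by gluing on
their pattern graphs in the same way. For a vertex $u$ of $K_0$, put $\mu(u)=u$
and $\gamma(u)=0$. For a nonterminal vertex $u$ of one of the discs, let
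$\mu(u)$ be the vertex of $\widehat K$ given by its pattern, and let $\gamma(u)$
be its depth in that disc.

\begin{lemma}\label{lem:replace}
For every vertex $u$ of $K$ and every vertex $v$ of $K_0$,
\[
d_K(u,v)=\gamma(u)+d_{\widehat K}(\mu(u),v).
\]
Every vertex and edge of $\widehat K$ is the image of one of $K$. Each edge
$uu'$ of $K$ either has $\mu(u)=\mu(u')$, or is mapped to an edge that has
length $1-\gamma(u)+\gamma(u')$ from $\mu(u)$ to $\mu(u')$.
\end{lemma}

\begin{proof}
In either graph, a walk to $v$ splits into edges of $K_0$ and segments that stay
in one disc and end at a terminal. All these segments start at terminals, except
for an initial segment, possibly empty, when $u$ is inside a disc. By
Lemma~\ref{lem:dist}, shortest segments between terminals have the same length
in both graphs. Shortest initial segments to a given terminal differ in length
by exactly $\gamma(u)$. This proves the equation. The other claims restate the
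definition of the pattern graph and~\eqref{eq:length}.
\end{proof}

We use two published tools. The first is the multiple-source shortest-path
algorithm of Klein~\cite{Kle}; see also~\cite{CCE}. Its input is a strongly
connected plane digraph of size $m$ with nonnegative lengths, and the vertices
$s_0,\ldots,s_{k-1}$ of one face. In $O(m\log m)$ time it computes shortest-path
trees $T_0,\ldots,T_{k-1}$, with $T_i$ directed toward $s_i$. They are given by
$T_0$ and by the lists of arcs in which consecutive trees differ, and these
lists have total size $O(m)$.

The second tool is the Euler-tour representation of a forest~\cite{Tar}. It
supports linking, cutting, reading a vertex label, and adding a value to all the
labels of one tree, each in $O(\log m)$ amortized time.

\begin{lemma}\label{lem:step}
Let $R'\subseteq R$ be pieces. Given $\Gamma_R$, one can construct
$\Gamma_{R'}$, together with the vertices and integers required
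by~\eqref{eq:rule}, in $O(|\Gamma_R|\log|G|)$ time.
\end{lemma}

\begin{proof}
Fix a face $h'$ of $R'$ and write $H=H_{h'}$. Let $D$ be the graph obtained by
cutting $\Gamma_R$, rather than $G$, along the boundary walk of $h'$. An edge of
$\Gamma_R$ has at most two copies among all these graphs $D$. It therefore
suffices to construct $\widehat H$ in $O(|D|\log|G|)$ time.

\emph{The graph $D$ determines $\widehat H$.} Each face $h$ of $R$ lies either
inside $h'$ or outside it. Let $K_0$ be the part of $H$ that comes from $R$.
Then $H$ is $K_0$ with the discs $H_h$, $h\subseteq h'$, glued on, and $D$ is
$K_0$ with their pattern graphs glued on. So Lemma~\ref{lem:replace} applies
with $K=H$ and $\widehat K=D$.

For a vertex $x$ of $D$, define $\Phi(x)$ by~\eqref{eq:phi} using distances in
$D$, and let $c_D(x)$ be the distance from $x$ to the set of terminals. The
distances to the terminals from $u$ in $H$ and from $\mu(u)$ in $D$ differ by
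the constant $\gamma(u)$. Hence
\begin{equation}\label{eq:transfer}
\Phi(u)=\Phi(\mu(u))\qquad\text{and}\qquad c(u)=\gamma(u)+c_D(\mu(u)),
\end{equation}
where $c(u)$ is the depth of $u$ in $H$. By Lemmas~\ref{lem:planar}
and~\ref{lem:replace}, $\widehat H$ is obtained from $D$ by identifying vertices
with equal $\Phi$, and removing loops and repeated edges.
By~\eqref{eq:length} and~\eqref{eq:transfer}, an arc from $x$ to $y$ of length
$\ell$ becomes an arc of length $\ell-c_D(x)+c_D(y)$. The values of $\Phi$ are
integer coordinates for a plane drawing of $\widehat H$. Sorting the edges
around each vertex, and reflecting if necessary, gives its embedding.

\emph{Computing $c_D$ and $\Phi$.} One run of Dijkstra's algorithm gives $c_D$.
For $\Phi$, run Klein's algorithm on $D$ and pass through the trees
$T_0,T_1,\ldots,T_{k-1},T_0$. The final transition changes $O(|D|)$ arcs. In a
dynamic forest, label each vertex $x$ with its distance $\delta(x)$ to its
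current root and with a vector $\varphi(x)$, initially zero.

To go from $T_i$ to $T_{i+1}$, first cut the arcs of $T_i\setminus T_{i+1}$, and
then link those of $T_{i+1}\setminus T_i$. Each operation changes $\delta$ by a
common amount $a$ on the tree that is detached or attached. Add $a$ to $\delta$
and $a\,v_i$ to $\varphi$ on that tree. During this transition $\delta(x)$
changes by $d_D(x,s_{i+1})-d_D(x,s_i)$ in total. Hence $\varphi=\Phi$ at the
end. There are $O(|D|)$ operations, all on $O(\log|G|)$-bit integers. Sorting by
$\Phi$ completes the construction of $\widehat H$.

\emph{The rules.} If $x$ is a vertex of $R'$, take $x$ itself and the integer
$0$. By Lemma~\ref{lem:replace}, both sides of~\eqref{eq:rule} then equal
$d_G(x,v)$.

Any other vertex $x$ of $\Gamma_R$ lies inside exactly one face $h'$ of $R'$.
Take the vertex $x'$ of $\Gamma_{R'}$ given by its class in $\widehat H_{h'}$,
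and the integer $c_D(x)$. To verify~\eqref{eq:rule}, choose a vertex $u$ of $G$
inside $h'$ with $\mu(u)=x$. Apply Lemma~\ref{lem:replace} to $K=G$, once with
$K_0=R$ and once with $K_0=R'$. For every vertex $v$ of $R'$ this gives
\[
\gamma(u)+d_{\Gamma_R}(x,v)=d_G(u,v)=c(u)+d_{\Gamma_{R'}}(x',v).
\]
Finally, $c(u)-\gamma(u)=c_D(x)$ by~\eqref{eq:transfer}.
\end{proof}

\begin{lemma}\label{lem:framework}
Given a hierarchy of cost $S$ and height $\eta$, the block procedure constructs
an SLP of size $O(S)$ for the distance matrix of the marked vertices in
$O(S\log|G|)$ time. From this SLP one obtains the maximum and the sum of every
row in $O(S)$ time, and any single entry in $O(\eta+1)$ time.
\end{lemma}

\begin{proof}
There is one variable for each vertex of each $\Gamma_R$, so the size is $O(S)$
by Observation~\ref{obs:size}. The rules are correct by~\eqref{eq:rule}. Steps
1--3 apply Lemma~\ref{lem:step} at most twice to each $\Gamma_R$. Step 4 needs
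$O(1)$ runs of Dijkstra's algorithm in the graph of each leaf. Maxima and sums
are computed bottom-up.

To find $d_G(u,v)$, follow parent pointers in the hierarchy from the leaf
assigned to $v$ up to the root. Then start at $X(G,u)$ and descend along this
path, adding up the integers in the rules. At the leaf, add the explicit entry
of $v$.
\end{proof}

\section{Constructing a Hierarchy}\label{sec:general}

To prove Theorem~\ref{thm:main}, it remains to supply a cheap hierarchy. Embed
the input graph in linear time, mark its $n$ vertices, and subdivide every edge
once. The resulting graph $G$ is bipartite, it has $O(n)$ edges, and the
distances between marked vertices are doubled. No separator theorem is needed,
because a tree has only one face.

\begin{lemma}\label{lem:tree}
The graph $G$ has a hierarchy of cost $O(n^{3/2})$, which can be found in
$O(n\log n)$ time.
\end{lemma}

\begin{proof}
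Take a spanning tree of the input graph. Any tree with $e\ge2$ edges splits, in
linear time, into two edge-disjoint subtrees with at most $2e/3$ edges each: one
groups the branches at a centroid. Split recursively until single edges remain.
The subdivisions of these trees are our pieces, and the subdivided spanning tree
is the only child of the root.

Let $r$ be a power of two, and consider the trees with between $r$ and $2r$
edges. An edge belongs to at most two of them, so there are $O(n/r)$ of them.
Each has a single face, of length $O(r)$, and therefore has cost
$O(\min\{n,r^2\})$. The total cost is
\[
O(n)+\sum_{r}O\Big(\frac nr\,\min\{n,r^2\}\Big)
=O\Big(\sum_{r\le\sqrt n}nr+\sum_{r>\sqrt n}\frac{n^2}{r}\Big)=O(n^{3/2}).
\qedhere
\]
\end{proof}

Lemmas~\ref{lem:framework} and~\ref{lem:tree} give the maximum and the sum of
every row in $O(n^{3/2}\log n)$ time. This proves Theorem~\ref{thm:main}.

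\section{Improvement for Small Faces}\label{sec:faces}

The pieces of Section~\ref{sec:general} have boundaries as long as the pieces
themselves. When the faces are small, the boundaries can have about the square
root of that length, and then each $\Gamma_R$ is on average no larger than $R$,
up to a constant factor. In this section we prove Theorem~\ref{thm:faces}.

Mark the $n$ vertices of the input graph. Place a new vertex in each face, and
join it to every corner of the face by an edge of length $\Delta$. The result is
a loopless plane graph $T$ with $O(n)$ faces, all of them triangles. Distances
between marked vertices do not change, because passing through a new vertex is
longer than walking around its face. Let $G$ be obtained from $T$ by replacing
each edge of length $\ell$ with a path of $2\ell$ unit edges. Then $G$ is simple
and bipartite.

We decompose $T$ by Miller's theorem~\cite{Mil}, in the following form. Consider
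a $2$-connected plane graph with $m$ faces, all triangles, and with nonnegative
face weights, none exceeding $2/3$ of the total. In $O(m)$ time one can find a
simple cycle of at most $\kappa\sqrt m$ edges with at most $2/3$ of the weight
on each side, where $\kappa$ is an absolute constant. The recursion below is a
variant of the standard one in~\cite{KMS}. We include it because we need both
connected pieces and a bound on the lengths of their holes.

\begin{lemma}\label{lem:separator}
The graph $G$ has a hierarchy of cost $O(\Delta^2n\log n)$ and height
$O(\log n)$, which can be found within the same time bound as its cost.
\end{lemma}

\begin{proof}
We construct connected subgraphs of $T$ and take their subdivisions as pieces.
Each subgraph $R$ \emph{owns} some of its faces, all of which are faces of $T$.
Let $t$ be the number of owned faces, and let $b$ be the total length of the
other faces of $R$. Then $2|R|=3t+b$, and the corresponding piece has cost
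$O(\Delta^2(t+b^2))$. The root $T$ owns all its faces. Fix a large constant
$\rho$, and then a sufficiently large constant $r_0$. A subgraph with
$t+b\le r_0$ is a leaf.

\emph{Splitting.} To split any other $R$, place an auxiliary vertex in each face
that $R$ does not own, and join it to every corner of that face. This creates
$b$ auxiliary triangles. The resulting graph is $2$-connected, since every face
is bounded by a cycle. Find a Miller cycle $C$ in it, with unit weights on the
auxiliary triangles if $b^2\ge\rho t$, and with unit weights on the owned
triangles otherwise.

For $i=1,2$, the child $R_i$ consists of the edges of $R$ that lie on $C$ or on
side $i$ of $C$. It owns the owned triangles of $R$ on that side. The child is
connected. Indeed, side $i$ together with $C$ is connected, and $C$ visits each
auxiliary vertex at most once. So the triangles of side $i$ around an auxiliary
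vertex are consecutive, and their edges in $R$ form a walk through all the
neighbors of that vertex on side $i$ or on $C$. Deleting the auxiliary vertices
therefore preserves connectivity.

We have $t_1+t_2=t$. If side $i$ contains $a_i$ auxiliary triangles, then
$a_1+a_2=b$ and $b_i\le a_i+|C|$. Also $|C|\le\kappa\sqrt{t+b}$.

\emph{Case $b^2\ge\rho t$.} By the choice of $\rho$ and $r_0$ we have
$|C|\le b/20$. Since $b/3\le a_i\le 2b/3$,
\[
b_i^2\le\big(\tfrac{43}{60}\big)^2b^2\le0.52\,b^2,\qquad
b_1^2+b_2^2\le\Big(\big(\tfrac{43}{60}\big)^2+\big(\tfrac{23}{60}\big)^2\Big)b^2
\le\tfrac23\,b^2 .
\]

\emph{Case $b^2<\rho t$.} By the choice of $r_0$ we have $b\le t$, and so
$|C|\le\kappa\sqrt{2t}$. For large $\rho$ this gives
\[
t_i\le\tfrac23\,t,\qquad b_i^2\le(b+|C|)^2\le b^2+\tfrac1{10}\rho t,\qquad
b_1^2+b_2^2\le3\rho t .
\]

In both cases the quantity $b^2+\rho t$ of a child is at most $0.9$ times that
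of its parent. Hence the height is $O(\log n)$. On each level the values $t$ sum
to $O(n)$. If $B_j$ is the sum of $b^2$ over level $j$, then $B_0=0$ and
$B_{j+1}\le\frac23B_j+O(n)$, so $B_j=O(n)$. Each level therefore has cost
$O(\Delta^2n)$. A split takes time linear in the size of the subgraph.
\end{proof}

Applying Lemma~\ref{lem:framework} to this hierarchy gives an SLP of size
$O(\Delta^2n\log n)$ in $O(\Delta^2n\log^2n)$ time. It yields all eccentricities
and distance sums, and it returns any distance in $O(\log n)$ time. This proves
Theorem~\ref{thm:faces}.

\section{Edit-Distance Interpretation}\label{sec:edit}

We finish with the grid studied in~\cite{HLLW}. Let $A=a_1\cdots a_n$ and
$B=b_1\cdots b_n$. By padding, we may assume that both strings have the same
length and that $n$ is a power of two. We also assume $W\ge1$.

The grid has a vertex $(i,j)$ for all $0\le i,j\le n$. The edges entering
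$(i,j)$ from $(i-1,j)$, $(i,j-1)$ and $(i-1,j-1)$ carry the costs of deleting
$a_i$, inserting $b_j$, and replacing $a_i$ by $b_j$. The edit distance between
$a_{i_0+1}\cdots a_i$ and $b_{j_0+1}\cdots b_j$ is the least cost of a directed
path from $(i_0,j_0)$ to $(i,j)$. We denote it by $E(i,j)$, with $(i_0,j_0)$
understood.

Our framework needs an undirected graph with positive lengths. Give each
horizontal or vertical edge a length equal to its cost plus $W$, and each
diagonal edge a length equal to its cost plus $2W$. Then forget the directions.

\begin{lemma}\label{lem:undirected}
For $i\ge i_0$ and $j\ge j_0$, the undirected distance between $(i_0,j_0)$ and
$(i,j)$ is
\[
\pi(i,j)=E(i,j)+W\,(i-i_0+j-j_0).
\]
\end{lemma}

\begin{proof}
An optimal directed path has length $\pi(i,j)$. For the lower bound, extend
$\pi$ to the whole grid by $\pi(i,j)=\pi(\max\{i,i_0\},\max\{j,j_0\})$. Since
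$\pi(i_0,j_0)=0$, it suffices to show that across every edge $\pi$ changes by at
most the length of that edge.

Inside the quadrant $i\ge i_0$, $j\ge j_0$, a forward edge increases $E$ by at
most its cost. A forward horizontal or vertical edge decreases $E$ by at most
$W$. This is because removing the last character of one string from an alignment
either removes an operation, or turns a replacement into an insertion or a
deletion. A diagonal edge therefore decreases $E$ by at most $2W$. So along
every forward edge of the quadrant, $\pi$ increases by an amount between zero
and the length of the edge.

Now take an edge that is not contained in the quadrant. The extension maps it to
a single vertex, or to a horizontal or vertical edge of the quadrant. In the
latter case, a horizontal or vertical edge is mapped to one of the same length.
A diagonal edge, whose length is at least $2W$, is mapped to an edge of length
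at most $2W$.
\end{proof}

Mark the grid vertices, and replace each edge of length $\ell$ with a path of
$2\ell$ unit edges. As $W$ is constant, this gives a simple bipartite plane
graph of size $O(n^2)$. For the hierarchy, halve the grid alternately in the two
directions until single cells remain. A subgrid with sides $\Theta(r)$ has
$O(r^2)$ edges and at most one hole, its outer face, which has length $O(r)$. So
each of the $O(\log n)$ levels has cost $O(n^2)$.

By Lemma~\ref{lem:framework}, the $n^{O(1)}$ distances of the grid are generated
by one SLP of size $O(n^2\log n)$. It is constructed in $O(n^2\log^2n)$ time,
and it returns any distance in $O(\log n)$ time. Halving that distance and
subtracting $W(i-i_0+j-j_0)$ gives the required edit distance, by
Lemma~\ref{lem:undirected}. This proves Theorem~\ref{thm:edit}.

\end{document}
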